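\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}{\overline}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\title{Koebe uniformization of planar packings}
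\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Sierpi\'nski packing with square-summable diameters has a packing-conformal parametrization in which the preimage of each peripheral continuum, and of each remaining point, is a round disk or a point. Thus the monotone uniformizing map of Ntalampekos can be replaced by a homeomorphism of quotient spheres, once countably many points are allowed to open into disks. These extra disks cannot be avoided. It suffices that the diameters be locally square-summable inside a domain, so the theorem also contains Koebe's conjecture, recently proved by OpenAI.
\end{abstract}

\maketitle

\section{Introduction}

In 1908 Koebe \cite{Koe08} asked whether each domain in the sphere $\Ch$ admits a conformal map onto a \textit{circle domain}, that is, a domain bounded by circles and points. He settled the finitely connected case \cite{Koe20}, and He--Schramm \cite{HS93} settled the countably connected case. Schramm \cite{Sch95} introduced transboundary modulus and used it to treat cofat domains. Further classes of domains were treated in \cite{ER24,KN26,LR26}. A proof for all domains appeared in a recent preprint of OpenAI \cite{Ope26}.

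The problem has a counterpart for sets without interior. Bonk \cite{Bon11} uniformized Sierpi\'nski carpets of uniform geometry by round carpets, and Ntalampekos \cite{Nta23} studied the case of non-uniform geometry. In his terminology, a \textit{Sierpi\'nski packing} is a sequence $\{q_i\}$ of pairwise disjoint non-separating continua with $\diam(q_i)\to0$. The same name is used for the set $Y=\Ch\setminus\bigcup q_i$. The main theorem of \cite{Nta23} states that if $\sum\diam(q_i)^2<\infty$, then $Y$ is the image of a packing by round disks $p_i$ under a monotone \textit{packing-conformal} map $H$.

That theorem leaves the fibers of $H$ uncontrolled unless $Y$ is cofat. The continuum $H^{-1}(q_i)$ may protrude from $p_i$, and nothing is said about the number or the shape of the non-trivial fibers over $Y$; see \cite[Remark 1.2]{Nta23}. We remove both defects, with no additional hypothesis. Below, $\sigma$ and $\Sigma$ are spherical distance and measure, and \textit{almost every curve} means every curve outside a family of $2$-modulus zero.

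\begin{theorem}\label{thm:main}
Let $Y=\Ch\setminus\bigcup q_i$ be a Sierpi\'nski packing by closed Jordan regions or points, with $\sum\diam(q_i)^2<\infty$. There exist a continuous, surjective, and monotone map $H\colon\Ch\to\Ch$ and a non-negative Borel function $\rho\in L^2(\Ch)$ with the following properties.
\begin{enumerate}[\upshape(A)]
\item Each set $p_i=H^{-1}(q_i)$ is a closed round disk or a point. If $q_i$ is a Jordan region, then $p_i$ is a disk and $H^{-1}(\inter q_i)=\inter p_i$.
\item For each $y\in Y$ the fiber $H^{-1}(y)$ is a point, apart from countably many $y$ for which it is a closed round disk.
\item For almost every curve $\gamma\colon[a,b]\to\Ch$,
\[
\sigma(H(\gamma(a)),H(\gamma(b)))\le\int_\gamma\rho\,ds+\sum_{i:p_i\cap|\gamma|\ne\emptyset}\diam(q_i).
\]
\item $\int_{H^{-1}(E)}\rho^2\,d\Sigma\le\Sigma(E\cap Y)$ for each Borel set $E$.
\end{enumerate}
\end{theorem}

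Conditions (C) and (D) express packing-conformality. The new information is the roundness in (A) and (B). It says that $H$ becomes a homeomorphism when all the disks in the source and all the $q_i$ in the target are collapsed to points. The exceptional disks in (B) are necessary.

\begin{prop}\label{prop:example}
There is a packing as in Theorem \ref{thm:main}, with $0\in Y$, such that $H^{-1}(0)$ is non-degenerate for every monotone map $H$ satisfying \textup{(A), (C), (D)}. In particular, no such $H$ is a homeomorphism of $\Ch$.
\end{prop}

We deduce Theorem \ref{thm:main} from a statement that allows arbitrary continua and needs only local summability. Let $\Omega\subset\Ch$ be a domain and let $\{q_i\}$ be a countable, possibly empty, family of pairwise disjoint non-separating continua in $\Omega$ such that
\begin{equation}\label{eq:local}
\sum_{i:q_i\cap K\ne\emptyset}\diam(q_i)^2<\infty\quad\text{for each compact }K\subset\Omega.
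\end{equation}
Set $Y=\Omega\setminus\bigcup q_i$. Collapse each $q_i$ and each component of $\Ch\setminus\Omega$ to a point, and let $\pi\colon\Ch\to\E$ be the quotient map. The decomposition is upper semicontinuous, so $\E$ is a topological sphere by Moore's theorem \cite{Moo25}.

\begin{theorem}\label{thm:general}
Under assumption \eqref{eq:local} there exist a continuous, surjective, and monotone map $h\colon\Ch\to\E$ and a non-negative Borel function $\rho\in L^2(\Ch)$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item Every fiber of $h$ is a closed round disk or a point. The fiber $p_i=h^{-1}(\pi(q_i))$ is non-degenerate whenever $q_i$ is.
\item For almost every curve $\gamma\colon[a,b]\to h^{-1}(\pi(\Omega))$,
\[
\dist\big(\pi^{-1}h(\gamma(a)),\pi^{-1}h(\gamma(b))\big)\le\int_\gamma\rho\,ds+\sum_{i:p_i\cap|\gamma|\ne\emptyset}\diam(q_i).
\]
\item $\int_{h^{-1}(\pi(E))}\rho^2\,d\Sigma\le\Sigma(E\cap Y)$ for each Borel set $E\subset\Ch$.
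\end{enumerate}
\end{theorem}

The case $\Omega=\Ch$ strengthens \cite[Theorem 1.3]{Nta23}. When there are no $q_i$, we recover the theorem of \cite{Ope26} that every domain is conformal to a circle domain; see Section \ref{sec:proofs}. The next consequence responds to \cite[Question 1.6]{Nta23}, which asks when the uniformizing packing of a carpet is again a carpet.

\begin{corollary}\label{cor:carpet}
Let $Z$ be a Sierpi\'nski carpet whose peripheral circles have square-summable diameters. There is a round Sierpi\'nski carpet $Z'$ and a map $H$ as in Theorem \ref{thm:main} such that $H(Z')=Z$ and $H$ is injective on $Z'$ outside its peripheral circles.
\end{corollary}

This applies almost surely to the $\mathrm{CLE}_\kappa$ carpet for $8/3<\kappa<4$, by a theorem of Doherty--Miller \cite{DM25} (obtained earlier, also for $\kappa=4$, in unpublished work of Rohde--Werness). They point out that the round packing of \cite{Nta23} is not known to be a carpet in this case.

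Here is the plan of the proof. We uniformize finitely connected approximations, and we constrain them by \textit{tests}: functions on $\E$ with square-summable jumps whose energy must stay bounded. In Section \ref{sec:limit} we choose a maximal family of tests that can be satisfied simultaneously, and pass to a limit $h$. Section \ref{sec:transfer} gives a criterion for a function to be compatible with this family. By maximality, such a function is already a transboundary Sobolev function in the coordinates of $h$. In Section \ref{sec:bypass} we apply this to certain distance functions, and find that the non-round parts of fibers can be bypassed at negligible cost. The Hahn--Banach theorem and an iteration then give a test that separates two points which no test can separate, unless all fibers are round.

The scheme owes much to \cite{Ope26}. That paper uses tests with square-summable boundary oscillation, transfers them to finite models by changing the conformal structure, and tests random paths against atomless measures before fusing them into one law. Its tests are smooth on an open set with totally disconnected complement in the quotient, and it exhausts that set by compact cores. A packing need not contain any open set, so we work in the coordinates of the limiting map instead. No result of \cite{Ope26} is used. We also borrow Morrey's choice of conformal structure \cite{Mor48}, Lebesgue's leveling of functions, the duality between modulus and random curves \cite{ADS15}, and the limiting argument of \cite[Section 4.3]{Nta23}.

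The proof uses Zorn's lemma and gives no uniqueness. We leave the following open.

\begin{question}
For a CLE carpet, is $H$ a homeomorphism between the carpets, and is it unique up to M\"obius transformations?
\end{question}

\section{Preliminaries}

\subsection{Notation and terminology}
Open balls are denoted by $\B(z,r)$ and open neighborhoods by $N_r(E)$. The symbol $\|\cdot\|$ is the norm of $L^2(\Ch,\Sigma)$ or of $\ell^2$. Weights $\rho,e,\tau\in L^2$ and $\alpha,\beta\in\ell^2$ are non-negative, and the former are Borel. We write $\osc_Ef=\diam f(E)$.

A map between topological spheres is \textit{monotone} if it is continuous and surjective and has connected fibers. These maps are exactly the uniform limits of homeomorphisms \cite{You48}, and they pull connected sets back to connected sets. We give $\E$ a metric $d$ that makes it isometric to the round sphere.

\textit{Curves} in $\Ch$ are compact, rectifiable, and non-constant, and $|\gamma|$ is the trace of $\gamma$. A \textit{path} is a curve made of finitely many circular arcs. We use Mazur's and Fuglede's lemmas as in \cite{HKST15}. A family has modulus zero if and only if some $\rho\in L^2$ has infinite integral along all its curves. Hence we may assume that subcurves of non-exceptional curves are non-exceptional. Also, almost every circle about a given point and almost every rotation of a given curve are non-exceptional. By the Cauchy--Schwarz inequality, if $0<r,t<1$, then
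\begin{equation}\label{eq:CL}
\int_{\partial\B(z,s)}\rho\,ds\le C\|\rho\|(\log(1/t))^{-1/2}
\end{equation}
for a set of radii $s\in(tr,r)$ of positive measure.

\subsection{Transboundary length}
Let $\{p_x\}_{x\in\D}$ be pairwise disjoint non-degenerate closed round disks with radii $r_x$, and let $X=\Ch\setminus\bigcup p_x$. For a curve, or a finite collection of curves, put
\[
\ell_{\rho,\alpha}(\gamma)=\int_\gamma\rho\,ds+\sum_{x\in\D:\,p_x\cap|\gamma|\ne\emptyset}\alpha(x).
\]

\begin{lemma}\label{lem:tau}
There is $\tau_\alpha$ with $\|\tau_\alpha\|\le C\|\alpha\|$ such that, for each curve $\gamma$, the disks that meet $|\gamma|$ and have $r_x\le\diam|\gamma|$ carry total weight at most $\int_\gamma\tau_\alpha\,ds$. At most $C_0$ other disks meet $|\gamma|$. Here $C,C_0$ are absolute constants. Consequently,
\begin{equation}\label{eq:tau}
\ell_{\rho,\alpha}(\gamma)\le\int_\gamma(\rho+\tau_\alpha)\,ds+C_0\sup\alpha .
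\end{equation}
Moreover, for $\eps>0$ each point $z$ is the center of arbitrarily small non-exceptional circles whose $\ell_{\rho,\alpha}$-length is less than $\eps$ if $z\in X$, and less than $\alpha(x)+\eps$ if $z\in p_x$.
\end{lemma}
\begin{proof}
Take $\tau_\alpha=\sum2\alpha(x)r_x^{-1}\one_{2p_x}$. The norm bound is Bojarski's lemma; see \cite[Lemma 2.7]{Nta23}. If $|\gamma|$ meets $p_x$ and $r_x\le\diam|\gamma|$, then $\gamma$ has length at least $r_x/2$ in $2p_x$. The larger disks are counted by comparing areas. For the last claim use \eqref{eq:CL}, and note that the disks which come close to $z$ without containing it have small weight.
\end{proof}

\begin{lemma}\label{lem:localize}
Let $\gamma$ be a path with $\ell_{\rho,\alpha}(\gamma)<\infty$ and let $A$ be a compact set of parameters with $\gamma(A)\subset X$. Let compact neighborhoods $A_s$ decrease to $A$ as $s\to0$, and let $\gamma_i$ be the restrictions of $\gamma$ to the components of $A_s$ that meet $A$. Then
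$\limsup_{s\to0}\sum_i\ell_{\rho,\alpha}(\gamma_i)\le\int_{\gamma|_A}\rho\,ds$.
\end{lemma}
\begin{proof}
The set $\gamma^{-1}(p_x)$ consists of a bounded number of intervals. If $\gamma_i$ meets $p_x$, its domain contains an endpoint of one of them. So each disk meets boundedly many $\gamma_i$, and it meets none for small $s$. Apply dominated convergence.
\end{proof}

Let $\mathbb E_\delta$ denote the Haar average over the rotations $Q$ of the sphere by an angle at most $\delta$. For $\varphi\in L^2$ the function $\varphi_\delta(z)=\mathbb E_\delta\varphi(Qz)$ is continuous, and $\varphi_\delta\to\varphi$ in $L^2$. Given a sequence $\delta_k\to0$, define the \textit{averaged length}
\[
\br\ell_{\rho,\alpha}(\gamma)=\limsup_{k\to\infty}\mathbb E_{\delta_k}\ell_{\rho,\alpha}(Q\gamma).
\]

\begin{lemma}\label{lem:average}
Given finitely many pairs $(\rho,\alpha)$, we can choose $\delta_k$ and an exceptional family so that $\br\ell_{\rho,\alpha}(\gamma)\le\ell_{\rho,\alpha}(\gamma)$ for each finite collection $\gamma$ of non-exceptional curves.
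\end{lemma}
We call such a sequence $\delta_k$ \textit{adapted} to these pairs.
\begin{proof}
Let $\tau_n$ be associated with the weight $\alpha\one_{\{\alpha<1/n\}}$. By Fuglede's lemma and a diagonal argument, we may arrange that along almost every curve $\int|\varphi_{\delta_k}-\varphi|\,ds\to0$ for $\varphi=\rho,\tau_1,\tau_2,\dots$, and $\int\tau_n\,ds\to0$. Among the finitely many disks with $\alpha\ge1/n$, those that miss $|\gamma|$ also miss its small rotations. Apply \eqref{eq:tau} to the remaining disks, let $k\to\infty$, and then let $n\to\infty$.
\end{proof}

\begin{definition}
A bounded function $f$ on an open set $G$ is \textit{controlled by $(\rho,\alpha)$} if it is continuous at each point of $G\cap X$, if $\lim_{s\to0}\osc_{N_s(p_x)}f\le\alpha(x)$ whenever $p_x\subset G$, and if $\osc_{|\gamma|}f\le\ell_{\rho,\alpha}(\gamma)$ for almost every path $\gamma$ in $G$.
\end{definition}

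\subsection{Smoothing and leveling}

\begin{lemma}\label{lem:smooth}
Let $f$ be a bounded function on an open set $G$. Suppose that each point has a neighborhood on which $f$ oscillates by less than $\eps$, and that $\osc_{|\gamma|}f\le\int_\gamma\rho\,ds+\eps$ for almost every path in $G$. Near any compact subset of $G$ there is a Lipschitz function $g$ with $|g-f|\le3\eps$ and $|\nabla g|\le\rho+e$, where $\|e\|$ is as small as we wish.
\end{lemma}
\begin{proof}
Let $G'\Subset G$ be a neighborhood of the compact set and let $\delta$ be small. Averaging over rotations gives $|f(z)-f(z')|\le\int_\gamma\rho_\delta\,ds+3\eps$ for \textit{every} path $\gamma$ in $G'$ from $z'$ to $z$. Let $g(z)$ be the infimum of $f(z')+\int_\gamma\rho_\delta\,ds$ over all such $z'$ and $\gamma$, the constant path included. Then $f-3\eps\le g\le f$ and $|\nabla g|\le\rho_\delta$.
\end{proof}

Let $h\colon\Ch\to\E$ be monotone and fix a small $r>0$. Call a continuum $C\subset\Ch$ \textit{large} if $\diam h(C)\ge r$. For a bounded function $f$ on $\Ch$ put
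\[
f^\flat(z)=\sup\{\textstyle\inf_Cf: C\ni z\text{ is large}\},\qquad f^\#=-(-f^\flat)^\flat .
\]

\begin{lemma}\label{lem:level}
We have $\osc_Cf^\#\le\osc_Cf$ for each continuum $C$, and $f^\#=f$ on each large continuum on which $f$ is constant. If $U$ is open and $\diam h(\br U)<r$, then $\inf_{\partial U}f^\#\le f^\#\le\sup_{\partial U}f^\#$ on $U$.
\end{lemma}
\begin{proof}
For $z,z'\in C$ we have $f^\flat(z)\le\sup_Cf$ and $f^\flat(z')\ge\min\{f^\flat(z),\inf_Cf\}$. This gives the first claim, and the second is clear. A large continuum that meets $U$ also meets $\partial U$. Hence $f^\flat\le\sup_{\partial U}f^\flat$ on $U$, and likewise $f^\#\ge\inf_{\partial U}f^\#$ on $U$. Let $t>\sup_{\partial U}f^\#$. Since $f^\flat\le f^\#$, we have $f^\flat<t$ on $\br U$. The closure of any component of $U$ meets a large continuum on which $f^\flat<t$. Their union shows that $f^\#\le t$ on that component.
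\end{proof}

\section{The limiting packing}\label{sec:limit}

From now on $\Omega$ and $\{q_i\}$ are as in Theorem \ref{thm:general}. Let $\Sigma_Y=\pi_*(\Sigma|_Y)$, a non-atomic measure on $\E$.

\subsection{Tests and models}

\begin{definition}
A \textit{test} is a triple $T=(I,\alpha,\nu)$ with the following properties.
\begin{itemize}
\item $\alpha\in\ell^2(\E)$, and $\nu\ll\Sigma_Y$ is a finite measure.
\item $I$ assigns to each $x\in\E$ a compact interval $I(x)\subset\R$ of length at most $\alpha(x)$, and the graph of $I$ is compact. We write $I(V)=\bigcup_{x\in V}I(x)$.
\item (Maximum principle) For each $\eps>0$ there is $r>0$ such that $I(V)\subset N_\eps(\conv I(\partial V))$ for all open sets $V$ with $\diam V<r$.
\end{itemize}
\end{definition}

Let $\eta$ be a Lipschitz function on $\Ch$ that is locally constant near $\Ch\setminus\Omega$. Its \textit{basic test} is given by $I(x)=\eta(\partial\pi^{-1}(x))$, $\alpha(x)=\diam I(x)$, and $\nu=\pi_*(|\nabla\eta|^2\Sigma|_Y)$. Here $I(x)$ is an interval since the boundary of a non-separating continuum is connected, and $\alpha\in\ell^2$ by \eqref{eq:local}. To check the maximum principle, note that $Z=\bigcup_x\partial\pi^{-1}(x)$ is compact. So $\diam\pi(\B(z,\eps))$ is bounded below for $z\in Z$. If $V$ is small, each point of $Z\cap\pi^{-1}(V)$ is thus within $\eps$ of $\partial\pi^{-1}(V)\subset Z\cap\pi^{-1}(\partial V)$.

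\begin{lemma}\label{lem:separate}
For each $\eps>0$ there is a finite set $\mathcal F_\eps$ of basic tests such that, whenever $d(x,y)\ge\eps$, one of them has $I(x)=\{0\}$ and $I(y)=\{1\}$.
\end{lemma}
\begin{proof}
The set $\pi(\Ch\setminus\Omega)\cup\{x,y\}$ is compact and totally disconnected. Split it into two disjoint compact sets containing $x$ and $y$, and take $\eta$ equal to $0$ and $1$ near their preimages. This works for all nearby pairs, so compactness finishes the proof.
\end{proof}

\begin{definition}
Fix three distinct points of $\E$. A \textit{model} consists of a monotone map $h\colon\Ch\to\E$ taking $0,1,\infty$ to these points, a finite set $B\subset\E$, and pairwise disjoint non-degenerate closed round disks $p_x\supset h^{-1}(x)$, $x\in B$. The model \textit{$\delta$-fits} $(I,\alpha,\nu)$ if $\diam h(p_x)\le\delta$ for $x\in B$ and there are $\rho,e$ with $h_*(\rho^2\Sigma)\le\nu$ and $\|e\|\le\delta$ such that
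\[
\diam I(h(|\gamma|))\le\ell_{\rho+e,\alpha}(\gamma)+\delta\quad\text{for almost every curve }\gamma.
\]
A family of tests is \textit{consistent} if for each finite subfamily, each finite $B_0\subset\E$, and each $\delta>0$, some model with $B\supset B_0$ $\delta$-fits all tests in the subfamily.
\end{definition}

All our models come from one construction. Let $h\colon\Ch\to\E$ be monotone, let $B,B'\subset\E$ be disjoint finite sets, and let $U_x$, $x\in B\cup B'$, be pairwise disjoint closed Jordan regions. For $x\in B$ assume that $h^{-1}(x)\subset U_x$ and $\diam h(U_x)\le\delta$. Give $D=\Ch\setminus\bigcup U_x$ a measurable Riemannian metric of bounded distortion. By the measurable Riemann mapping theorem and Koebe's theorem, there is a homeomorphism $\Phi$ of $\Ch$ that is quasiconformal on $D$, is conformal almost everywhere on $D$ for this metric, and takes each $U_x$ to a round disk. After a M\"obius normalization, $h\circ\Phi^{-1}$ and the disks $\Phi(U_x)$, $x\in B$, form a model.

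\begin{lemma}\label{lem:round}
In this situation, let $g$ be Lipschitz on $\br D$ and let $J_x\supset g(\partial U_x)$ be compact intervals. Suppose that:
\begin{enumerate}[\upshape(a)]
\item $I(h(z))\subset N_\eps(g(z))$ for $z\in D$, and $I(h(U_x))\subset N_\eps(J_x)$ for all $x\in B\cup B'$;
\item $\diam J_x\le\alpha(x)\one_B(x)+\beta(x)$;
\item $|\nabla g|\le\rho+e$ and $h_*(\rho^2\,dA)\le\nu$, where gradient, area $dA$, and $\|e\|$ refer to the chosen metric.
\end{enumerate}
Then the model $C(\delta+\eps+\|\beta\|+\|e\|)$-fits $(I,\alpha,\nu)$.
\end{lemma}
\begin{proof}
The function $g'=g\circ\Phi^{-1}$ is continuous up to the boundary and lies in $W^{1,2}(\Phi(D))$. The bounds in (c) pass to $g'$ by conformal invariance. For almost every $\gamma$, the union of $g'(|\gamma|\cap\Phi(D))$ and the intervals $J_x$ of the disks met by $\gamma$ is connected. Its measure is at most $\int_\gamma|\nabla g'|\one_{\Phi(D)}\,ds+\sum\diam J_x$, and its $\eps$-neighborhood contains $I(h(\Phi^{-1}|\gamma|))$. Absorb $\beta$ by \eqref{eq:tau}.
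\end{proof}

The basic tests are consistent. Indeed, given finitely many $\eta$, choose a compact $K\subset\Omega$ outside which they are locally constant. Choose $B\supset B_0$ so large that the $q_i$ meeting $K$ with $\pi(q_i)\notin B$ have small diameters and small total area. Apply Lemma \ref{lem:round} to $h=\pi$, with $B'=\emptyset$, the spherical metric, thin neighborhoods $U_x$ of $\pi^{-1}(x)$, and $g=\eta$, $\rho=|\nabla\eta|\one_Y$, $e=|\nabla\eta|\one_{D\setminus Y}$.

By Zorn's lemma we fix a \textit{maximal} consistent family $\A$ containing the basic tests. The sets of models that appear in the definition of consistency form a filter base, and we fix an ultrafilter containing them. Limits of models $M=(h_M,B_M,\{p_{x,M}\})$ are taken along this ultrafilter. A property holds for \textit{most} $M$ if it holds on a set in the ultrafilter.

\subsection{Existence of the limiting map}

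\begin{lemma}
The maps $h_M$ converge uniformly to a monotone map $h\colon\Ch\to\E$.
\end{lemma}
\begin{proof}
Let $\eps>0$ be small and suppose that $M$ $\delta$-fits the tests in $\mathcal F_\eps$, with $\delta<\min\{\eps,1/2\}$. By \eqref{eq:CL}, each $z$ is the center of a non-exceptional circle $\Gamma$ of radius in $(s,1/10)$ on which $\int(\rho+e+\tau_\alpha)\,ds<1/2$ for all these tests. Here $s>0$ depends only on $\eps$. By Lemmas \ref{lem:tau} and \ref{lem:separate}, each arc of $\Gamma$ that avoids at most $C_0$ exceptional disks has image of diameter at most $\eps$. So do these disks. Hence $h_M(\Gamma)$ lies in a closed ball $V$ of radius $C\eps$. The set $h_M^{-1}(\E\setminus V)$ is connected and misses $\Gamma$, so one side of $\Gamma$ is mapped into $V$. It is the inner side, since the outer side contains two of the points $0,1,\infty$. Thus $\diam h_M(\B(z,s))\le C\eps$ for all $z$ and most $M$, which gives uniform convergence.
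\end{proof}

For each $x\in\E$ let $K_x=h^{-1}(x)$ and $p_x=\lim p_{x,M}$. Then $p_x\subset K_x$, and $p_x$ is a closed round disk or a point. \textit{Our goal is to prove that $K_x=p_x$ for all $x$.} Let $\D$ be the countable set of those $x$ for which $p_x$ is non-degenerate, and let $X=\Ch\setminus\bigcup_{x\in\D}p_x$. Unless a model is specified, lengths now refer to these disks.

The \textit{lift} of a test $T=(I,\alpha,\nu)\in\A$ is the function $w_T(z)=\lim\max I(h_M(z))$. Note that $w_T(z)\in I(h(z))$.

\begin{lemma}\label{lem:equi}
Let $z\in X$ and $\eps>0$. There is a neighborhood $U$ of $z$ such that $I(h_M(U))\subset N_\eps(w_T(z))$ for most $M$. In particular, $w_T$ is continuous at $z$.
\end{lemma}
\begin{proof}
Choose a ball $\br\B(z,r)$ that misses the disks $p_x$ with $x\in\D$ and $\alpha(x)\ge\eps$, and whose image under $h$ is small enough for the maximum principle. Let $t$ be small. For most $M$, each disk $p_{x,M}$ with $\alpha(x)\ge\eps$ misses this ball or has radius less than $tr$. By \eqref{eq:CL} and Lemma \ref{lem:tau}, there is $s\in(tr,r)$ such that $\Gamma=\partial\B(z,s)$ satisfies $\diam I(h_M(\Gamma))\le C\eps$. The set $V=\{x:h_M^{-1}(x)\subset\B(z,s)\}$ is open, $\partial V\subset h_M(\Gamma)$, and $h_M(\B(z,s))\subset V\cup h_M(\Gamma)$. The maximum principle gives $\diam I(h_M(\B(z,tr)))\le C\eps$.
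\end{proof}

\subsection{Regularity of the lifts}

\begin{lemma}\label{lem:regular}
For each $T=(I,\alpha,\nu)\in\A$ there is $\rho_T$ with $h_*(\rho_T^2\Sigma)\le\nu$ such that $\osc_{|\gamma|}w_T\le\ell_{\rho_T,\alpha}(\gamma)$ for almost every curve. Thus $w_T$ is controlled by $(\rho_T,\alpha)$ on $\Ch$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:equi} and the Lindel\"of property, there is a sequence of models that $1/n$-fit $T$, such that $h_n\to h$ uniformly, $p_{x,n}\to p_x$ whenever $\alpha(x)>0$, and $w_n=\max I\circ h_n\to w_T$ pointwise on $X$. Let $\rho_n,e_n$ be the corresponding functions, and let $\tau_{n,k}$ be associated in the $n$-th model with $\alpha\one_{\{\alpha<1/k\}}$. Pass to a subsequence along which $\rho_n\to\rho_T$ and $\tau_{n,k}\to\tau_k$ weakly. Then $\|\tau_k\|\to0$. If $K$ is compact and $V\supset h(K)$ is open, then $\int_K\rho_T^2\le\liminf\int_K\rho_n^2\le\nu(V)$. Hence $h_*(\rho_T^2\Sigma)\le\nu$.

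For almost every curve $\gamma$, with endpoints $z,z'\in X$, we have
\[
|w_n(z)-w_n(z')|\le\int_\gamma(\rho_n+e_n+\tau_{n,k})\,ds+\sum_{\substack{\alpha(x)\ge1/k\\ p_{x,n}\cap|\gamma|\ne\emptyset}}\alpha(x)+\frac{C_0}k+\frac1n .
\]
Almost every curve misses the countably many degenerate $p_x$ with $\alpha(x)>0$. Mazur's and Fuglede's lemmas allow us to let $n\to\infty$ and then $k\to\infty$. This gives $|w_T(z)-w_T(z')|\le\ell_{\rho_T,\alpha}(\gamma)$.

Suppose that $z\in p_x$, $x\in\D$. If also $z'\in p_x$, the inequality is trivial. Otherwise $\gamma$ visits $X$ arbitrarily soon after its last visit to $p_x$, since an interval is not a non-trivial countable disjoint union of closed sets. At these points $w_T$ approaches $I(x)$, and the rest of $\gamma$ misses $p_x$. The same applies at $z'$. So the inequality holds for all endpoints, and we apply it to subcurves.
\end{proof}

\begin{lemma}
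The set of $x$ with non-degenerate $K_x$ has $\Sigma_Y$-measure zero.
\end{lemma}
\begin{proof}
All fibers of diameter at least $1/n$ meet a finite union of non-exceptional circles. Let $\Gamma$ be one of them, and let $\eta_1,\eta_2$ be compactly supported Lipschitz functions in $\Omega$ that are smooth coordinates on a small ball. Since $\Gamma$ meets each disk in an arc, Lemma \ref{lem:regular} shows that the pair of their lifts has bounded variation on $\Gamma\cap X$. Its image therefore has area zero. At $z$ with $h(z)\in\pi(Y)$ the lifts equal $\eta_j(\pi^{-1}h(z))$. Thus $\Sigma_Y(h(\Gamma\cap X))=0$, while $\D$ is countable.
\end{proof}

Choose a Borel $\Sigma_Y$-null set $N\subset\E$ that contains these points and carries the part of $h_*\Sigma$ singular to $\Sigma_Y$. Put $R=\Ch\setminus h^{-1}(N)$. Then $R\subset X$, the fibers through points of $R$ are singletons, and $h_*(\Sigma|_R)\ll\Sigma_Y$. Each $\rho_T$ vanishes almost everywhere outside $R$, and we redefine it to vanish everywhere there.

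\subsection{Links and thin sets}
A \textit{link} is a non-degenerate continuum, contained in $X$ and in a fiber of $h$, on which $w_T$ is constant for every $T\in\A$. A compact set $J\subset X$ is \textit{thin} if $w_T(J)$ has Lebesgue measure zero for every $T\in\A$. Finite unions of links are thin.

\begin{lemma}\label{lem:links}
If $x\notin\D$, then $K_x$ is a point or a link. If $x\in\D$ and $z\in K_x\setminus p_x$, then there is an increasing sequence of links containing $z$ whose distance to $p_x$ tends to zero.
\end{lemma}
\begin{proof}
For $z\in K_x\setminus p_x$, let $W$ be the union of $p_x$ and the set of points of $K_x$ at which all lifts take the same values as at $z$. It is compact by Lemma \ref{lem:equi}. We show that the component of $W$ containing $z$ meets $p_x$. Both assertions then follow: the first from the continuity of the lifts on $X$, the second by removing small neighborhoods of $p_x$. The lifts are locally constant on $(\inter K_x)\setminus p_x$ by Lemma \ref{lem:regular}. So, after moving $z$ along a geodesic, we may assume that $z\in\partial K_x\setminus p_x$.

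If the claim fails, there is an open set $U\ni z$ with $\br U\cap p_x=\emptyset$ and $\partial U\cap W=\emptyset$. By compactness and Lemma \ref{lem:equi}, there are $\eps>0$ and finitely many tests such that for most $M$ each $\zeta\in\partial U$ satisfies
\begin{equation}\label{eq:either}
d(h_M(\zeta),x)>\eps\quad\text{or}\quad\dist(I(h_M(\zeta)),w_T(z))>\eps\text{ for one of these tests.}
\end{equation}
Take $z'\in U\setminus K_x$ very close to $z$, and follow the geodesic from $z'$ towards $z$ until it meets $K_x$. Let $C$ be the union of its image under $h$ and a tiny closed ball about $h(z')$. The lifts are continuous at $z$, and $\alpha(y)\to0$ as $y\to x$ with $y\ne x$. So we can arrange that $C\subset\B(x,\eps)$ and that $I(C\setminus\{x\})\subset N_\eps(w_T(z))$ for our tests. For most $M$, the continuum $h_M^{-1}(C)$ contains $z'$, and it contains $h_M^{-1}(x)\subset p_{x,M}$, which misses $\br U$. It therefore contains a point $\zeta\in\partial U$ with $h_M(\zeta)\ne x$. This contradicts \eqref{eq:either}.
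\end{proof}

\begin{lemma}\label{lem:thin}
If $F\subset\E\setminus\D$ is compact and $\inf_{x\in F}\diam K_x>0$, then $J=h^{-1}(F)$ is thin.
\end{lemma}
\begin{proof}
Let $T\in\A$. The fibers over $F$ are links, and they all meet a finite union of non-exceptional circles. So it suffices to show that $w_T(J\cap\Gamma)$ is null for such a circle $\Gamma$. This follows from Lemmas \ref{lem:regular} and \ref{lem:localize}, because $\rho_T=0$ on $J$.
\end{proof}

\section{Transfer of functions}\label{sec:transfer}

For a bounded function $f$ on $\Ch$ define the intervals
\[
I_f(x)=\bigcap_{s>0}\br{\conv}\,f(h^{-1}(\B(x,s))),\qquad x\in\E .
\]

\begin{definition}
Let $\rho\in L^2$ and $\alpha\in\ell^2(\E)$. We say that $f$ is \textit{transferable with data $(\rho,\alpha)$} if $\diam I_f\le\alpha$ and the following holds for all small $\eps>0$. For each closed set $V\subset\E$ whose interior contains $\{\alpha\ge\eps\}$, there are a thin set $J$ and a function $f'$ on $G=\Ch\setminus(J\cup h^{-1}(V))$ such that $f'$ is controlled by $(\rho,\alpha)$ and $|f'-f|\le\eps$ on $G$.
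\end{definition}

No regularity is required across $J$. The next statement, which is the only place where maximality is used, shows that this freedom is illusory.

\begin{prop}\label{prop:transfer}
Let $f$ be transferable with data $(\rho,\alpha)$, and let $f^\#$ be its leveling at any small scale $r$. Then there is $T\in\A$ such that $w_T(z)\in I_{f^\#}(h(z))$ for all $z$, and $\osc_{|\gamma|}w_T\le\ell_{\rho\one_R,\alpha}(\gamma)$ for almost every curve.
\end{prop}
\begin{proof}
Put $\nu=h_*(\rho^2\one_R\Sigma)$. By Lemma \ref{lem:level}, $I_{f^\#}$ satisfies the maximum principle, and $\diam I_{f^\#}(C)\le\diam I_f(C)$ for each continuum $C\subset\E$. Thus $T=(I_{f^\#},\alpha,\nu)$ is a test, and a model that $\delta$-fits $(I_f,\alpha,\nu)$ also $\delta$-fits $T$. We will show that $\A\cup\{T\}$ is consistent. Then $T\in\A$, and Lemma \ref{lem:regular} applies. Since $h$ is injective on $R$, the inequality $h_*(\rho_T^2\Sigma)\le\nu$ gives $\rho_T\le\rho\one_R$ almost everywhere, as required.

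Fix tests $(I_j,\alpha_j,\nu_j)\in\A$, $1\le j\le k$, a finite set $B_0$, and $\delta>0$. Denote their lifts by $f_j$ and the functions from Lemma \ref{lem:regular} by $\rho_j$. Put $(I_0,\alpha_0,\rho_0)=(I_f,\alpha,\rho)$ and $a=\sum_{j=0}^k\alpha_j$. For small $\eps$ let
\[
B=B_0\cup\{a\ge\eps\},\qquad\theta=\eps\sqrt{1+\#B}+\|a\one_{\E\setminus B}\| .
\]
Then $\theta\to0$ as $\eps\to0$. The constants $C$ below do not depend on $\eps$.

\smallskip\noindent\textit{Step 1: the holes.}
Choose closed balls $V_x$ centered at $x\in B$ such that the doubled balls $2V_x$ are disjoint, have diameter less than $\delta$, and satisfy $I_j(2V_x)\subset N_\eps(I_j(x))$ for $0\le j\le k$. Let $J$ and $f_0=f'$ be given by transferability for $V=\bigcup V_x$.

The set $\bigcup_{j\ge1}f_j(J)$ is compact and null. So for some $t>0$ its $t$-neighborhood $W$ has measure less than $\eps$. The function $\Theta(s)=\int_0^s\one_{\R\setminus W}$ is $1$-Lipschitz, is locally constant on $W$, and satisfies $|\Theta(s)-s|\le\eps$. Choose $\eps'\in(0,\eps)$ much smaller than $t$, and let
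\[
B'=\{x\in\D\setminus V:a(x)\ge\eps'\}.
\]
Choose disjoint closed Jordan regions $U_x$ with smooth boundaries as follows. For $x\in B$, let $U_x\subset h^{-1}(2V_x)$ be a neighborhood of $h^{-1}(V_x)$. For $x\in B'$, let $U_x$ be a neighborhood of $p_x$ that misses $J$ and on which each $f_j$ oscillates by at most $2a(x)$. Let $D=\Ch\setminus\bigcup U_x$.

\smallskip\noindent\textit{Step 2: the functions.}
Outside $h^{-1}(V)\cup\bigcup_{x\in B'}p_x$, all disks have weight $a(x)<\eps'$. By \eqref{eq:tau} and Lemma \ref{lem:smooth} we obtain Lipschitz functions $g_j$ with
\begin{equation}\label{eq:gj}
|g_j-f_j|\le C\eps',\qquad|\nabla g_j|\le\rho_j+e_j,\qquad\|e_j\|\le C\theta .
\end{equation}
For $j\ge1$ they are defined on $\br D$. The function $g_0$ is defined on $\br D$ minus a neighborhood of $J$, which can be taken as small as we wish.

The lifts are continuous at the points of $J$. So $J$ has a neighborhood $Z_1$, missing $U_x$ for $x\in B'$, such that $g_j(Z_1\cap\br D)\subset W$ for $j\ge1$. Replace $g_j$ by $\Theta\circ g_j$ for $j\ge1$. Then $\nabla g_j=0$ on $Z_1$, and the gradient bound in \eqref{eq:gj} persists.

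Since $\diam I_f<\eps$ outside $B$, a partition of unity gives a Lipschitz function on $\br D$ within $C\eps$ of $f$. Glue it to $g_0$ with a cutoff that equals $1$ near $J$ and is supported in $Z_1$. Now $g_0$ is Lipschitz on $\br D$, with no gradient bound on $Z_1$.

By construction, all $g_j$ satisfy conditions (a) and (b) of Lemma \ref{lem:round}, with $C\eps$ in place of $\eps$ and $\beta=C\eps\one_B+Ca\one_{B'}$. For $x\in B$ we take $J_x=\br{N_{C\eps}(I_j(x))}$. For $x\in B'$ we take $J_x=g_j(\partial U_x)$, which has length at most $2a(x)+C\eps'\le Ca(x)$. Note that $\|\beta\|\le C\theta$.

\smallskip\noindent\textit{Step 3: the conformal structure.}
Let $Z=(D\setminus R)\cup(D\cap Z_1)$. Keep the spherical metric on $D\setminus Z$. On $Z$ use the metric $\sum_{j=0}^kdg_j^2+\lambda^2d\sigma^2$ with a small $\lambda>0$; it has bounded distortion. In this metric $|\nabla g_j|\le1$, so the energy of each $g_j$ on $Z$ is at most the area of $Z$. By the Cauchy--Binet formula, this area is at most
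\[
\sum_{0\le i<j\le k}\int_Z|\nabla g_i||\nabla g_j|\,d\Sigma+O(\lambda),
\]
with spherical gradients. In each term $j\ge1$, so $\nabla g_j=0$ on $Z_1$ and $|\nabla g_j|\le e_j$ outside $R$. Hence the area is at most $C\theta$ for small $\lambda$. Condition (c) of Lemma \ref{lem:round} therefore holds with $\rho_j\one_{D\setminus Z}$ and an error of norm at most $C\sqrt\theta$. The resulting model $C(\delta+\sqrt\theta)$-fits all $k+1$ triples, which proves consistency.
\end{proof}

\section{Bypassing the fibers}\label{sec:bypass}

\subsection{Chains}
A \textit{chain} $\gamma$ is a finite sequence of paths and links. Each link is equipped with an initial and a terminal point, and each piece starts where the previous one ends. The trace $|\gamma|$ is the union of the pieces. We assign a parameter interval to each piece, so that $h\circ\gamma$ is a continuous map into $\E$. The lengths $\ell(\gamma)$ and $\br\ell(\gamma)$ refer to the collection of paths in $\gamma$. We also write $L(\gamma)$ for the sum of the averaged lengths of the individual paths, so $\br\ell\le L$.

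\begin{lemma}\label{lem:chain}
Let $T\in\A$ and suppose that $w_T$ is controlled by $(\rho,\alpha)$. Then $|w_T(z)-w_T(z')|\le L_{\rho,\alpha}(\gamma)$ for every chain $\gamma$ with endpoints $z,z'\in X$.
\end{lemma}
\begin{proof}
Merge consecutive paths, which does not increase $L$. Now every path has its endpoints in $X$, where $w_T$ is continuous. Average the length inequality over its rotations and pass to the limit. On links $w_T$ is constant.
\end{proof}

Call a finite measure $\mu$ on $\E$ \textit{simple} if it is the sum of finitely many atoms and a non-atomic measure carried by a set $F_0$ as in Lemma \ref{lem:thin}. We abbreviate $\mu(\{x\})$ to $\mu(x)$.

\begin{lemma}[Bypass]\label{lem:bypass}
Let $\rho\in L^2$ vanish outside $X$, let $\beta\in\ell^2(\D)$, let $\delta_k$ be adapted to $(\rho,\beta)$, and let $\mu$ be simple. Let $\gamma$ be a chain from $z_0$ to $z_1$ that misses $p_x$ for each atom $x\in\D$ of $\mu$. Suppose that $h(z_j)$ is neither in $\D$ nor an atom, and let $C_j\ni z_j$ be continua with non-degenerate images under $h$. Then
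\[
\inf_{\gamma'}\big(L_{\rho,\beta}(\gamma')+\mu(h(|\gamma'|))\big)\le7L_{\rho\one_R,\beta}(\gamma),
\]
where $\gamma'$ ranges over the chains from $C_0$ to $C_1$, including the trivial ones.
\end{lemma}
\begin{proof}
Call the expression in parentheses the \textit{cost} of $\gamma'$. Let $\Delta(z)$ be the infimal cost of a chain from $C_0$ to $z$, with $\Delta=0$ on $C_0$. Fix a finite $m$ with $0\le m\le\inf_{C_1}\Delta$. Let $u=(\min\{\Delta,m\})^\#$, leveled at a scale for which $C_0,C_1$ are large. Cost is subadditive, so by Lemma \ref{lem:level} the oscillation of $u$ on a path or a link is at most its cost. We claim that $u$ is transferable with data $(\rho,\alpha)$, where $\alpha(x)=7(\beta(x)+\mu(x))$.

Fix $x\in\E$ and $\eps>0$. By Lemmas \ref{lem:tau} and \ref{lem:average}, each $z\in K_x$ is the center of arbitrarily small circles $\Gamma_z$ of cost less than $\beta(x)+\mu(x)+\eps$. If $z\in X$, the term $\beta(x)$ can be omitted. Inside $\Gamma_z$ the function $u$ obeys the maximum principle of Lemma \ref{lem:level}. In particular, $u$ is continuous at $z$ if $z\in X$ and $\mu(x)=0$.

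If $x\notin\D$, then by Lemma \ref{lem:links} either $K_x$ is a point or all these circles meet the link $K_x$. Suppose that $x\in\D$. If $z\in p_x$, then $\Gamma_z$ meets $\inter p_x$. Otherwise Lemma \ref{lem:links} gives a link that joins $\Gamma_z$ to a circle $\Gamma_{z'}$ with $z'\in\partial p_x$. A path in $\inter p_x$ costs at most $\beta(x)+\mu(x)$, and a link in $K_x$ costs $\mu(x)$. So any two of our circles lie in a connected union of at most five paths and two links, on which $u$ oscillates by at most $\alpha(x)+5\eps$. The interiors of the circles cover $K_x$, hence $\diam I_u(x)\le\alpha(x)$.

Finally, almost every path that avoids the thin set $h^{-1}(F_0)$ and the fibers over the atoms costs at most its $\ell_{\rho,\beta}$-length. This proves the claim, with $u'=u$ and $J=h^{-1}(F_0)$.

Let $T$ be given by Proposition \ref{prop:transfer}. We have $u^\#=0$ on $C_0$, $u^\#=m$ on $C_1$, and $\alpha(h(z_j))=0$. Thus $w_T(z_0)=0$ and $w_T(z_1)=m$. Lemma \ref{lem:chain} gives $m\le L_{\rho\one_R,\alpha}(\gamma)=7L_{\rho\one_R,\beta}(\gamma)$, because $\gamma$ stays away from the disks over the atoms.
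\end{proof}

\subsection{Plans}
Fix disjoint small closed balls $E_0,E_1\subset\E$. Let $\gamma$ be a closed chain such that $h(|\gamma|)$ misses both. The \textit{parity} of $x\notin h(|\gamma|)$ is the winding number modulo $2$ of $h\circ\gamma$ about $x$, with the center of $E_0$ as the point at infinity. We call $\gamma$ a \textit{wall} if the points of $E_1$ are odd. The diameters of walls, and of their images, are bounded below.

A \textit{plan} $P$ is a random wall, depending in a Borel way on finitely many real parameters, with the following properties.
\begin{itemize}
\item Only finitely many continua occur as links, and the distance from $h(|\gamma|)$ to $E_0\cup E_1$ is bounded below.
\item There is a bounded function $\varrho_P$ such that $\mathbb E\int_\gamma\rho\,ds=\int\rho\varrho_P\,d\Sigma$ for all Borel $\rho\ge0$.
\item The function $\alpha_P(x)=P(|\gamma|\cap p_x\ne\emptyset)$ lies in $\ell^2(\D)$.
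\end{itemize}
We extend $\alpha_P$ by zero to $\E$. Almost surely, the paths of $\gamma$ are non-exceptional for any given family of modulus zero. Mixtures of plans are plans. The function
\[
\kappa_P(x)=P\big(x\in h(|\gamma|)\big)
\]
is upper semicontinuous on $\E$ by Fatou's lemma. It counts visits to the whole fiber $K_x$, while $\alpha_P$ counts only visits to the disk. Our aim is to close this gap.

For a closed ball $V\subset\E$ and $j\in\{0,1\}$, let $P^j(V)$ be the probability that $h(|\gamma|)$ misses $V$ and that $V$ has parity $j$. We call $P'$ an \textit{$\eps$-perturbation} of $P$ if
\[
(P')^j(\br\B(x,s))\ge P^j(\br\B(x,s+\eps))\quad\text{for all }x,s,j .
\]
The $\eps$-perturbations of $P$ form a convex set. Suppose that $\eps$ is less than the distance from the walls of $P$ to $E_0\cup E_1$. If the two random walls can be coupled so that their images are uniformly $\eps$-close after reparametrization, then geodesic homotopy shows that $P'$ is an $\eps$-perturbation of $P$.

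\begin{lemma}\label{lem:stream}
Let $J$ be the union of the links of a plan $P$. There is a function $\phi_P\colon\Ch\to[0,1]$ that is controlled by $(C\varrho_P\one_X,\alpha_P)$ on $\Ch\setminus J$ and satisfies
\[
P^1(V)\le\phi_P\le1-P^0(V)\quad\text{on }h^{-1}(V)
\]
for each closed ball $V$. Moreover, $\kappa_P(x)=0$ if $K_x$ is a point.
\end{lemma}
\begin{proof}
Let $\gamma$ be a wall. If $z,z'$ lie in one component of $\Ch\setminus|\gamma|$ and $h(z),h(z')\notin h(|\gamma|)$, then $h(z)$ and $h(z')$ have the same parity. To see this, join $z$ to $z'$ in that component, replace each link by a nearby path with the same endpoints, and approximate $h$ by a homeomorphism.

Let $O_\gamma$ be the union of the components that contain a point with odd image. The condition $z\in O_\gamma$ is stable under small changes of $|\gamma|$ and $h\circ\gamma$, so we may define $\phi_P(z)=P(z\in O_\gamma)$. The stated inequalities follow. The oscillation of $\phi_P$ on a connected set is at most the probability that $|\gamma|$ meets the set. In particular, $\osc_{p_x}\phi_P\le\alpha_P(x)$. If $\B(z,2s)$ is small and misses $J$, then
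\[
P\big(|\gamma|\cap\B(z,s)\ne\emptyset\big)\le\frac1s\int_{\B(z,2s)}\varrho_P\,d\Sigma .
\]
This proves the last claim of the lemma. It also shows that $\phi_P$ is locally Lipschitz outside $J$, with $|\nabla\phi_P|\le C\varrho_P$. For almost every path $\lambda$ outside $J$, the interval $\phi_P(|\lambda|)$ is covered by the intervals $\phi_P(p_x)$ of the disks met by $\lambda$ and a set of measure at most $\int_\lambda|\nabla\phi_P|\one_X\,ds$.
\end{proof}

\begin{lemma}\label{lem:thicken}
For each wall $\gamma$ and all large $k$ there is a plan $P_k$ such that, as $k\to\infty$, the images of its walls converge uniformly to $h\circ\gamma$ after reparametrization, and
$\limsup_k\mathbb E_{P_k}\ell_{\rho,\beta}\le\br\ell_{\rho,\beta}(\gamma)$ for all $\rho\in L^2$ and $\beta\in\ell^2(\D)$.
\end{lemma}
\begin{proof}
Put $\delta=\delta_k$. Apply a random rotation $Q$ by an angle at most $\delta$ to all paths of $\gamma$, and leave the links in place. At each initial or terminal point $a$ of a link, join $Qa$ to that link along the circle about $a$ through $Qa$, going counterclockwise to the first intersection. This gives a random wall. The point $Qa$ has density at most $C\delta^{-2}$ on $\B(a,\delta)$. It follows that $\varrho_{P_k}$ is bounded and that $\alpha_{P_k}(x)\le C(k,\gamma)r_x$. So $P_k$ is a plan. By \eqref{eq:tau}, the expected length of the arc at $a$ is at most
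\[
C\|(\rho+\tau_\beta)\one_{\B(a,\delta)}\|+C_0\sup\{\beta(x):p_x\cap\B(a,\delta)\ne\emptyset\}.
\]
This tends to zero, because $a\in X$.
\end{proof}

\subsection{Improving a plan}

\begin{prop}\label{prop:step}
Let $P$ be a plan, let $\psi>\alpha_P$ be continuous on $\E$, and let $\eps>0$. There is an $\eps$-perturbation $P'$ of $P$ with
\[
\|(\varrho_{P'}-\varrho_P)_+\one_X\|<\eps,\qquad\|(\alpha_{P'}-\alpha_P)_+\|<\eps,\qquad\kappa_{P'}<\psi .
\]
\end{prop}
\begin{proof}
We may assume that $\eps$ is smaller than the radii of $E_0,E_1$ and than their distance to the walls of $P$.

\smallskip\noindent\textit{Step 1: duality.}
Since $\alpha_P$ is upper semicontinuous, $\psi'=\psi-t\ge\alpha_P$ for some $t>0$. Let $\mathcal K\subset L^2(X)\oplus\ell^2(\D)\oplus C(\E)$ consist of the triples that majorize $(\varrho_{P'},\alpha_{P'},\kappa_{P'})$ for some $\eps$-perturbation $P'$. This set is convex, and it suffices to show that $(\varrho_P,\alpha_P,\psi')$ lies in its closure. If not, the Hahn--Banach theorem gives a separating functional $(\rho,\beta,\mu)$. It is non-negative, since $\mathcal K$ is closed under increasing the entries. Extend $\rho$ by zero outside $X$. As $\kappa_{P'}$ is upper semicontinuous and $\psi'\ge\alpha_P$, there is $c>0$ such that all $\eps$-perturbations satisfy
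\begin{equation}\label{eq:dual}
\mathbb E_{P'}\big[\ell_{\rho,\beta}(\gamma)+\mu(h(|\gamma|))\big]\ge\mathbb E_P\big[\ell_{\rho,\beta+\mu}(\gamma)\big]+c .
\end{equation}
On the right, $\beta+\mu$ is the weight $x\mapsto\beta(x)+\mu(x)$ on $\D$.

By Lemma \ref{lem:stream} we may discard the part of $\mu$ on points with degenerate fibers. By inner regularity we may discard a further small mass and assume that $\mu$ is simple, at the price of halving $c$. We will contradict \eqref{eq:dual}.

\smallskip\noindent\textit{Step 2: one wall.}
Put $\eps_1=\eps/5$. Let $(\rho',\beta')$ be the sum of $(\rho,\beta)$ and the pairs $(\rho_T,\alpha|_\D)$ for $T=(I,\alpha,\nu)\in\mathcal F_{\eps_1}$. Choose $\delta_k$ adapted to $(\rho,\beta)$, $(\rho',\beta')$, and $(\rho'\one_R,\beta')$. By Lemmas \ref{lem:separate} and \ref{lem:chain}, each chain $\lambda$ satisfies
\begin{equation}\label{eq:confine}
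L_{\rho'\one_R,\beta'}(\lambda)<1\quad\Longrightarrow\quad\diam h(|\lambda|)\le\eps_1 .
\end{equation}
Here we used that a non-degenerate continuum in $\E$ has a dense subset outside $\D$.

Let $\gamma$ be a wall of $P$ whose paths are non-exceptional and have finite $\ell_{\rho',\beta'}$-length. Obtain $\mu_\gamma$ from $\mu$ by removing the atoms $x\in\D$ whose disks meet $|\gamma|$. Let $F$ be the union of $F_0$ and the remaining atoms, and let $A$ be the set of parameters at which $h\circ\gamma\in F$. On $A$ the wall lies in $X\setminus R$. By \eqref{eq:confine}, $A$ is not the whole parameter circle. If $A$ is empty, put $\gamma'=\gamma$.

Otherwise, choose a small $s>0$ different from all the numbers $\dist(x,F)$, $x\in\D$. Let $\gamma_1,\dots,\gamma_n$ be the subchains given by the components of $\{\dist(h\circ\gamma,F)\le s\}$ that meet $A$. There are finitely many by uniform continuity. Lemma \ref{lem:average} and the argument of Lemma \ref{lem:localize} give
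\[
\sum_iL_{\rho'\one_R,\beta'}(\gamma_i)\to0\quad\text{as }s\to0 .
\]
The endpoints of $\gamma_i$ are mapped outside $\D\cup F$. Let $C_0$ be the trace of $\gamma_i$ up to the first time that $\dist(h\circ\gamma,F)=s/2$, and let $C_1$ be its trace after the last such time. Lemma \ref{lem:bypass}, applied to $(\rho',\beta')$ and $\mu_\gamma$, gives chains $\gamma_i'$ from $C_0$ to $C_1$ such that
\[
\sum_i\big(L_{\rho',\beta'}(\gamma_i')+\mu_\gamma(h(|\gamma_i'|))\big)
\]
is as small as we wish. In each $\gamma_i$, replace the part between the endpoints of $\gamma_i'$ by $\gamma_i'$, and call the result $\gamma'$. By \eqref{eq:confine}, $h\circ\gamma'$ is $2\eps_1$-close to $h\circ\gamma$, so $\gamma'$ is a wall. The retained parts of $\gamma$ avoid $h^{-1}(F)$. Using Lemma \ref{lem:average} for these parts, we get in either case
\[
\br\ell_{\rho,\beta}(\gamma')+\mu(h(|\gamma'|))\le\ell_{\rho,\beta+\mu}(\gamma)+c/4 .
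\]
Apply Lemma \ref{lem:thicken} to $\gamma'$, and note that $\mu(N_r(h(|\gamma'|)))\to\mu(h(|\gamma'|))$ as $r\to0$. We obtain a plan $P_\gamma$ whose walls have images $3\eps_1$-close to $h\circ\gamma$, with
\[
\mathbb E_{P_\gamma}\big[\ell_{\rho,\beta}+\mu(h(|\cdot|))\big]\le\ell_{\rho,\beta+\mu}(\gamma)+c/2 .
\]

\smallskip\noindent\textit{Step 3: all walls.}
Partition the walls of $P$ into countably many Borel classes within which the maps $h\circ\gamma$ are uniformly $\eps_1$-close. Select finitely many classes of positive probability so that the remaining probability, multiplied by $\mu(\E)$, is less than $c/4$. In each selected class choose a wall $\gamma$ as in Step 2 for which $\ell_{\rho,\beta+\mu}(\gamma)$ is at most its conditional mean, and replace the class by $P_\gamma$. Keep the remaining classes. The result is an $\eps$-perturbation of $P$ that violates \eqref{eq:dual}.
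\end{proof}

\begin{prop}\label{prop:limit}
For each plan $P_0$ and $\eps>0$ there is $T\in\A$ such that $w_T=j$ on $h^{-1}(\inter E_j)$ for $j=0,1$, and $\osc_{|\gamma|}w_T\le\ell_{C\varrho,\alpha}(\gamma)$ for almost every curve, where $\|\varrho-\varrho_{P_0}\one_X\|\le\eps$ and $\|\alpha-\alpha_{P_0}\|\le\eps$.
\end{prop}
\begin{proof}
Given $P_n$, let
\[
\psi_n(x)=2^{-n}+\sup_y\big(\alpha_{P_n}(y)-n\,d(x,y)\big).
\]
Proposition \ref{prop:step} gives an $\eps_n$-perturbation $P_{n+1}$ of $P_n$ with $\kappa_{P_{n+1}}<\psi_n$, where $\eps_n\le2^{-n-1}\eps$. By Fatou's lemma and compactness there is $s_n>0$ such that, for every $x$, the $P_{n+1}$-probability that $h(|\gamma|)$ meets $\br\B(x,2s_n)$ is less than $\psi_n(x)$. We choose the later parameters so that $\sum_{l>n}\eps_l\le s_n$.

Define $\varrho$ and $\alpha$ by adding all the positive parts of the increments to $\varrho_{P_0}\one_X$ and $\alpha_{P_0}$. They majorize every $\varrho_{P_n}\one_X$ and $\alpha_{P_n}$, and they satisfy the stated norm bounds. The function $\psi_n$ is at most $2^{-n}+\sup_y(\alpha(y)-n\,d(x,y))$, and these continuous functions decrease to $\alpha$.

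By Lemma \ref{lem:stream} and the definition of a perturbation, all values $\phi_{P_l}(z)$ with $l>n$ and $h(z)\in\br\B(x,s_n)$ lie in one interval of length at most $\psi_n(x)$. So $f=\limsup_l\phi_{P_l}$ satisfies
\[
\diam I_f\le\alpha\quad\text{and}\quad|\phi_{P_{n+1}}-f|\le\psi_n\circ h .
\]
If the interior of $V$ contains $\{\alpha\ge t\}$, then by compactness $\psi_n<t$ outside $V$ for large $n$. Thus $f$ is transferable with data $(C\varrho,\alpha)$: take $f'=\phi_{P_{n+1}}$, and let $J$ be the union of the links of $P_{n+1}$. Also $f=j$ on $h^{-1}(E_j)$. Apply Proposition \ref{prop:transfer}, leveling at a scale for which these two continua are large.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:general}]
\textit{Roundness.} Suppose that $K_x\ne p_x$ for some $x$. By Lemma \ref{lem:links} there is a link $\Lambda\subset K_x$. Pick distinct points $z_0,z_1\in\Lambda$ and disjoint small closed balls $E_0,E_1\subset\E\setminus\{x\}$. Collapse the disks $p_y$, $y\in\D$, to points; the quotient is a sphere by Moore's theorem. In it, join $z_j$ to $h^{-1}(E_j)$ by disjoint arcs. Pulling back, we get disjoint continua $C_j\supset\{z_j\}\cup h^{-1}(E_j)$, each of which contains every disk that it meets.

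Choose a Jordan path separating $C_0$ from $C_1$. It is a wall, as one sees by approximating $h$ by homeomorphisms. Let $P_0$ be a plan given by Lemma \ref{lem:thicken}, supported in a compact set that misses $C_0\cup C_1$. The union of this compact set and all disks that meet it is again compact and misses $C_0\cup C_1$. Choose connected open neighborhoods $W_j$ of $C_j$ that miss this union. Then $\varrho_{P_0}=0$ on $W_j$, and $\alpha_{P_0}=0$ for all disks that meet $W_j$.

Both $\Lambda\cap W_j$ and $h^{-1}(\inter E_j)$ contain non-degenerate continua. So the curves that join them in $W_j$ form a family of positive modulus. For $\eps>0$ let $T$ be given by Proposition \ref{prop:limit}, and let $t$ be the constant value of $w_T$ on $\Lambda$. By \eqref{eq:tau}, almost every curve of this family satisfies $|t-j|\le\int e\,ds+C_0\eps$, for a function $e$ with $\|e\|\le C\eps$. Hence $|t-j|\le C'\eps$ for both $j=0$ and $j=1$, with $C'$ independent of $\eps$. This is absurd for small $\eps$. Therefore $K_x=p_x$ for all $x$.

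\smallskip\noindent\textit{Non-degeneracy.} Suppose that $p_i$ is a point $z$, and let $y\in\partial q_i$. Choose $y_n\to y$ outside $q_i$. By \eqref{eq:local} the sets $\pi^{-1}(\pi(y_n))$ shrink to $y$, and any points $z_n\in h^{-1}(\pi(y_n))$ converge to $z$. For the basic test $T$ of any $\eta$, Lemma \ref{lem:equi} gives $\eta(y)=\lim w_T(z_n)=w_T(z)$. So every $\eta$ is constant on $\partial q_i$, and $q_i$ is a point.

\smallskip\noindent\textit{Conformality.} Let $\zeta_k$ be uniformly dense among the $1$-Lipschitz functions on $\Ch$. Let $\chi_l$ be Lipschitz functions with compact support in $\Omega$, equal to $1$ on open sets $\Omega_l$ that exhaust $\Omega$. Let $T_{k,l}$ be the basic test of $\chi_l\zeta_k$, and put $V_l=\{x:\pi^{-1}(x)\subset\Omega_l\}$. Each function $\rho_{k,l}=\rho_{T_{k,l}}\one_{h^{-1}(V_l)}$ vanishes outside $R$ and satisfies $h_*(\rho_{k,l}^2\Sigma)\le\Sigma_Y$. Since $h$ is injective on $R$, the same is true of $\rho=\sup\rho_{k,l}$. This is (iii).

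A curve $\gamma$ as in (ii) has $h(|\gamma|)\subset V_l$ for some $l$. On $h^{-1}(V_l)$ the lift of $T_{k,l}$ at $z$ belongs to $\zeta_k(\pi^{-1}h(z))$. On $V_l$ the weight of $T_{k,l}$ is at most $\diam(q_i)$ at $\pi(q_i)$ and is zero elsewhere. Apply Lemma \ref{lem:regular}, and let $\zeta_k$ approach the distance function of $\pi^{-1}h(\gamma(a))$. This gives (ii).
\end{proof}

We record why this contains Koebe's conjecture. Let $O\subset Y$ be a domain, and consider $H=\pi^{-1}\circ h$ on $h^{-1}(\pi(O))$. By (ii), $H\in W^{1,2}_{\mathrm{loc}}$ and its operator norm satisfies $|DH|\le\rho$. The map is proper and monotone, so after a reflection it has degree $1$. For non-negative $\varphi\in C_c(O)$, the degree formula and (iii) give
\[
\int\varphi\,d\Sigma=\int(\varphi\circ H)J_H\,d\Sigma\le\int(\varphi\circ H)|DH|^2\,d\Sigma\le\int\varphi\,d\Sigma .
\]
Hence $J_H=|DH|^2$ almost everywhere, and $H$ is holomorphic by Weyl's lemma. Its fibers are connected, so it is conformal. If there are no $q_i$ and $O=\Omega$, then $h^{-1}(\pi(\Omega))$ is a circle domain by (i).

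\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:general} with $\Omega=\Ch$. Let $p_i'=p_i$ if $q_i$ is non-degenerate, and let $p_i'$ be a point of $p_i$ otherwise. We use the following case of \cite[Theorem 6.1]{Nta23}. Suppose that the $q_i$ are closed Jordan regions or points with square-summable diameters, that the $p_i'$ are disjoint round disks or points of matching type, and that $h$ is a monotone map with $h(p_i')=\pi(q_i)$ satisfying (ii) and (iii) for these disks. Then there is a monotone map $H\colon\Ch\to\Ch$ with $\pi\circ H=h$ and $H^{-1}(\inter q_i)=\inter p_i'$ that satisfies (C) and (D) for some $\rho\in L^2$.

Our map satisfies these hypotheses. The identity $\pi\circ H=h$ gives $H^{-1}(q_i)=p_i$ and $H^{-1}(y)=h^{-1}(\pi(y))$ for $y\in Y$. So (A) and (B) follow from (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:carpet}]
Apply Theorem \ref{thm:main} to the closures $q_i$ of the peripheral disks. Let $Z'$ be the complement of the interiors of all the disks in (A) and (B). These closed disks are pairwise disjoint, $H(Z')=Z$, and $H$ is injective outside them. An open set missing all of them would be mapped injectively into $Z$, which is impossible by invariance of domain. Hence $Z'$ has empty interior and is a round carpet.
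\end{proof}

That a point component can correspond to a disk is known for domains; see \cite{LR26} and the references there. The following example has square-summable diameters.

\begin{proof}[Proof of Proposition \ref{prop:example}]
For $k\ge2$, divide the annulus $\{e^{-k-1}<|z|<e^{-k}\}$ into $k^2$ congruent sectors. Inside each one take a closed annular sector, so large that the uncovered part of the annulus has measure at most $2^{-k}$ with respect to $|z|^{-2}\,dx\,dy$. Let $q_i$ be these closed sectors and let $\beta(i)$ be their angular widths. Then $\sum\diam(q_i)^2\le C\sum k^2e^{-2k}<\infty$ and $\sum\beta(i)^2\le C\sum k^{-2}<\infty$.

Suppose that $H$ satisfies (A), (C), (D) and that $H^{-1}(0)=\{z_0\}$. As shown above, $H$ is conformal or anticonformal over the domain $Y\setminus\{0\}$. Let $g=|\nabla\arg H|$ over $Y\cap\{0<|z|<e^{-2}\}$, and let $g=0$ elsewhere. Then $g\in L^2$ by conformal invariance. Lemma \ref{lem:tau}, applied to the disks $p_i$, gives arbitrarily small circles $\Gamma$ about $z_0$ with $\ell_{g,\beta}(\Gamma)<1$. But $H(\Gamma)$ winds around $0$, so $\arg H$ takes every value on $\Gamma$. This forces $\ell_{g,\beta}(\Gamma)\ge2\pi$, a contradiction.
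\end{proof}

\end{document}
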